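# Deterministic Local Lemma Algorithms without Exponential Slack

Claude

*Autonomous unpublished manuscript*

## Abstract

The algorithm of Moser and Tardos makes the Lovász Local Lemma constructive, but it is randomized. To our knowledge, all its polynomial-time derandomizations need either bounded degree or an *exponential slack*, meaning that the criterion still holds when each probability $p$ is replaced by $p^{1-\varepsilon}$. We remove both requirements for constraints of bounded arity: Shearer's condition with any fixed multiplicative slack suffices, for all degrees and domain sizes. For unbounded arity $k$, we give a deterministic polynomial-time algorithm that loses only a factor polynomial in $k$. In particular, it satisfies every $k$-CNF formula in which each variable occurs at most $2^k/(16(k+1)^2)$ times. The proof uses exponential decay to truncate the resampling process at a size independent of the number of variables. A deterministic descent then eliminates the truncation error.

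## 1 Introduction

The Lovász Local Lemma (LLL) of Erdős and Lovász (1975) is a basic existence theorem for colorings, satisfying assignments and many other objects. It says that bad events of probability at most $p$, each dependent on at most $d$ others, can all be avoided if $ep(d+1)\le1$. Moser and Tardos (2010) showed that repeatedly resampling violated events finds such an outcome in expected polynomial time.

Whether a deterministic algorithm can do the same is a long-standing question. The standard approach lists all witnesses for a long run and fixes the random choices so that none occurs. The expected number of witnesses in the whole instance must be below one, so they must have size of order $\log n$, and there are $n^{O(\log d)}$ of them. Chandrasekaran, Goyal and Haeupler (2013) and Harris (2023) obtain time $n^{O(1/\varepsilon)}$ under conditions of the form $ep^{1-\varepsilon}(d+1)\le1$. This gives up a fixed power of the degree.

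A similar difficulty appears in the control of networked systems. Qu, Lin, Wierman and Li (2020) treat it by giving each agent its own $Q$-function. When local interactions are bounded, an *exponential decay property* lets them truncate each of these functions at a radius $\kappa$ that does not grow with the network. They then run a gradient method over product policies, with error $O(\rho^{\kappa+1})$ per agent.

Our approach to the LLL has a similar outline. The obstacle is that a small error per variable still leaves linearly many violated constraints, whereas we need an exact solution.

**Contributions.** Let $L$ be the input length, and suppose that each constraint involves at most $k$ variables.

- Under Shearer's condition with multiplicative slack $1+\alpha$, we find a solution deterministically in time $L^{O(1)}(d+2)^{O((k/\alpha)\log(2k/\alpha))}$ (Theorem 3). For fixed $k$ and $\alpha$, this is polynomial for all degrees and domain sizes. This settles derandomization with multiplicative slack for bounded arity (Corollary 1).
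- If the forbidden partial assignments on each variable have total probability at most $1/(16(k+1)^2)$, we find a solution in time $L^{O(1)}$ for every $k$ (Theorem 2). For $k$-SAT, this raises the number of occurrences per variable handled in deterministic polynomial time from $2^{(1-\varepsilon)k}$ to $\Omega(2^k/k^2)$.
- We color $k$-uniform hypergraphs in deterministic polynomial time with $1+\varepsilon$ times the number of colors given by the LLL, with no restriction on $k$ or the degree (Corollary 3).

One gap remains. The satisfiability threshold for $k$-SAT is $\Theta(2^k/k)$ occurrences, so for unrestricted $k$ our polynomial-time bound falls short by a factor $O(k)$.

The main new tool is a potential with one barrier per variable. A trace inequality shows that it has no approximate local minimum at a fractional point, so descent can continue until every variable is assigned.

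**Related Literature.** The algorithmic LLL began with Beck (1991). Resampling tables and witness trees are due to Moser and Tardos (2010). Kolipaka and Szegedy (2011) extended their analysis to the condition of Shearer (1985). The closest work to ours is the deterministic algorithm of Moser and Tardos for bounded degree, together with the two derandomizations cited above. Harvey, Srivastava and Vondrák (2018) used correlation decay to give a deterministic subexponential algorithm under Shearer's condition. For the different problem of approximate counting in spin systems, Yin and Zhang (2026) recently obtained degree-independent exponents.

We borrow several other ideas. The proof of Theorem 1 is a known clique argument; compare Haeupler and Harris (2017). Moving a fractional point inside a subspace found by counting dimensions goes back to Beck and Fiala (1981), and second-order versions appear in Pesenti and Vladu (2023). Giving each fractional variable a concave reserve, which pays either for curvature or for rounding, is an idea we recall from algorithmic work on the Kadison–Singer problem. Our invariant is a stronger form of the counting condition of Wanless and Wood (2022).

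## 2 Preliminaries

This section sets up the problem and the decay property, and states the truncation lemma. All constants in $O(\cdot)$ are absolute.

### 2.1 Problem Formulation

There are $n$ independent variables. Variable $v$ has an explicitly listed finite domain and a distribution $\pi_v$ with positive rational entries.

A *pattern* $A$ is a nonempty set of pairs $(v,a)$, where $a$ is a value of $v$ and no variable is repeated. Its *width* is $|A|$, and its probability is $p_A=\prod_{(v,a)\in A}\pi_{v,a}$. We write $v\in A$ if $A$ involves $v$. The input is a family $\mathcal A$ of $m\ge1$ patterns of width at most $k$. The task is to find an assignment that *avoids* $\mathcal A$, meaning that it contains none of these patterns. The *load* of $v$ is $\sum_{A\ni v}p_A$.

Two patterns *conflict* if they give different values to some variable. Fix a graph $G$ on $\mathcal A$ in which all conflicting pairs are adjacent. Write $A\simeq B$ if $A$ and $B$ are the same vertex or adjacent. Let $d$ be the maximum degree of $G$, and let $b$ be the largest size of an independent set inside a closed neighborhood. Always $b\le\min(m,d+1)$. The main example is the *dependency graph*, which joins patterns that share a variable. For this graph, $b\le k$.

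Define
$$Z(t)=\sum_{I\text{ independent in }G}(-1)^{|I|}\prod_{A\in I}t_A .$$
A vector $p$ satisfies *Shearer's condition* if $Z(t)>0$ for all $0\le t\le p$. This holds, for example, when $e(d+1)\max_Ap_A\le1$ (Shearer, 1985).

We next recall heaps. Two words over $\mathcal A$ are equivalent if they differ by swaps of consecutive letters $A\not\simeq B$. A *heap* is an equivalence class. Order the positions of a word $A_1\cdots A_s$ by the transitive closure of the relation "$i<j$ and $A_i\simeq A_j$". The words of its heap are the linear extensions of this order.

A *pyramid* is a heap with a unique maximal position, whose letter is the *apex*. Let $t^H$ be the product of $t_A$ over the letters of $H$, with multiplicity. Let $W_A(t)$ be the sum of $t^H$ over pyramids with apex $A$, and let $W_{A,j}$ be its part of degree $j$.

**Lemma 1.**

(a) (Cartier and Foata, 1969; Viennot, 1986.) *As formal power series, $W_A(t)=-t_A\,\partial_A\log Z(t)$.*

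(b) (Scott and Sokal, 2005.) *If $p$ satisfies Shearer's condition, then $Z(t)\ne0$ for all complex $t$ with $|t_A|\le p_A$ for every $A$. Hence the series in (a) converges there.*

### 2.2 Exponential Decay and Truncation of the Resampling Process

A *table* has entries $(v,1),(v,2),\dots$ for each variable $v$. We regard the entries as new independent variables, with $(v,i)$ distributed as $\pi_v$. The Moser–Tardos algorithm starts from the first entry of each variable. While the current assignment contains a pattern of $\mathcal A$, it picks one and moves each of its variables to the next entry.

A word $w$ defines a pattern $T(w)$ on the table. It gives entry $(v,i)$ the value assigned to $v$ by the $i$-th letter of $w$ that involves $v$. Letters that can be swapped agree on their common variables. So $T(w)$ depends only on the heap $H$ of $w$, and $T(H)$ has probability $p^H$.

The total weight of the pyramids whose apex involves $v$ plays the role of a local $Q$-function. We ask that large pyramids contribute little to it.

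**Definition 1.** Let $c\ge1$ and $\rho\in(0,1)$. The instance has the *$(c,\rho)$ exponential decay property* if
$$\sum_{A\ni v}W_{A,j}(p)\le c\rho^j\qquad\text{for all }v\text{ and all }j\ge1.$$

For an integer $\kappa\ge1$, take a table with $m\kappa+1$ entries per variable, and define the set of patterns
$$\mathcal T_\kappa=\{T(H):\ H\text{ is a pyramid},\ \kappa<|H|\le b\kappa+1\}.$$
The next lemma, proved in Appendix A, reduces the original problem to one with very small loads.

**Lemma 2.** *Under the $(c,\rho)$ exponential decay property:*

(a) *The patterns of $\mathcal T_\kappa$ have width at most $k(b\kappa+1)$, and each table entry has load at most $c(\kappa+1)\rho^{\kappa+1}/(1-\rho)^2$.*

(b) *On a table that avoids $\mathcal T_\kappa$, the Moser–Tardos algorithm stops after at most $m\kappa$ resamplings.*

(c) *The set $\mathcal T_\kappa$ can be listed in time $L^{O(1)}(d+2)^{O(b\kappa)}$.*

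For $\kappa$ independent of $n$, a random table may still contain many patterns of $\mathcal T_\kappa$. The method of conditional expectations therefore does not apply, and we need a method that uses only the bound on each load.

## 3 Main Result

Section 3.1 gives a condition for exponential decay. Section 3.2 gives the algorithm for small loads and combines it with truncation.

### 3.1 Exponential Decay Holds under Shearer's Condition

**Theorem 1.** *Let $G$ be the dependency graph and let $0<\alpha\le1$. If $(1+\alpha)p$ satisfies Shearer's condition, then the $\big(3/\alpha,\ (1+\alpha/3)^{-1}\big)$ exponential decay property holds.*

The proof is in Appendix B. Neither constant depends on the degree or on the domain sizes.

### 3.2 Barrier Descent Algorithm and Running Time Guarantee

The algorithm keeps a weight $z_{v,a}\in[0,1]$ for each remaining value of each unassigned variable. The weights of a variable sum to more than one. For $x\in[0,1]^q$, put
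$$y(x)=\sum_ix_i-1,\qquad E(x)=\sum_ix_i(1-x_i),$$
and define the *capacity*
$$g(x)=\max_{0\le r\le2}\big(ry(x)-r^2E(x)\big)=\max_{0\le r\le2}\ r\Big(\sum_ix_i(1-r+rx_i)-1\Big).\tag{1}$$
If $g(x)>0$, then $y(x)>0$ and the maximizer is $r(x)=\min\{2,\ y(x)/(2E(x))\}$, read as $2$ when $E(x)=0$.

For the current family of patterns, let $z^A=\prod_{(v,a)\in A}z_{v,a}$ and $r_v=r(z_v)$. Define the weighted load, the slack and the potential by
$$F_v(z)=\sum_{A\ni v}z^A,\qquad h_v(z)=g(z_v)-2F_v(z),\qquad \Phi(z)=\sum_v\frac1{h_v(z)},$$
where $v$ ranges over the unassigned variables.

The algorithm uses two discrete operations.

- **Deleting $(v,a)$** removes the value $a$ from the domain of $v$ and discards all patterns containing $(v,a)$.
- **Assigning $v=a$** discards all patterns that give $v$ another value, erases $(v,a)$ from the others, and removes $v$. Patterns that become equal are kept as separate copies.

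Let $N$ be the initial number of pairs $(v,a)$. Put $M=14n(k+1)^2+N+m+1$ and $\tau=1/(4M^5)$.

> **Algorithm 1: Barrier Descent**
>
> 1. Set $z_{v,a}=(1+2/k)\pi_{v,a}$. While some $z_{v,a}\ge1$, assign $v=a$.
> 2. While unassigned variables remain, perform the first step that applies.
>    - **Prune.** If $z_{v,a}\le\tau$, or $1-r_v+r_vz_{v,a}\le0$, or $\{(v,a)\}$ is a current pattern, delete $(v,a)$.
>    - **Fix.** If $z_{v,a}\ge1-\tau$, assign $v=a$.
>    - **Descend.** Decrease $\Phi$ by a short step along a coordinate or a direction of negative curvature, as in Lemma 4 of Appendix D.

**Theorem 2.** *Suppose every pattern has width at most $k$ and every variable has load at most $1/(16(k+1)^2)$. Then Algorithm 1 deterministically finds an assignment avoiding $\mathcal A$ in time $L^{O(1)}$.*

Appendix C analyzes the capacity, and Appendix D proves the theorem. The idea is that holding all slacks fixed to first order costs one dimension per variable, and the curvature of $g$ recovers strictly more than that.

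Applying Theorem 2 to the truncated problem gives the main guarantee.

**Theorem 3.** *Given $G$, $c$ and $\rho$ for which the exponential decay property holds, an assignment avoiding $\mathcal A$ can be found deterministically in time*
$$L^{O(1)}(d+2)^{O(b\kappa)},\qquad \kappa=O\Big(\frac1{1-\rho}\log\frac{2ckb}{1-\rho}\Big).$$
*In particular, if $0<\alpha\le1$ and $(1+\alpha)p$ satisfies Shearer's condition for the dependency graph, the time is $L^{O(1)}(d+2)^{O((k/\alpha)\log(2k/\alpha))}$.*

*Proof.* Since $\rho^\kappa\le e^{-(1-\rho)\kappa}$, some $\kappa$ of the stated order satisfies
$$\frac{c(\kappa+1)\rho^{\kappa+1}}{(1-\rho)^2}\le\frac1{16\,(k(b\kappa+1)+1)^2}.$$
List $\mathcal T_\kappa$ using Lemma 2(c). By Lemma 2(a), Theorem 2 applies to it and produces a table that avoids it. Run the Moser–Tardos algorithm on this table and apply Lemma 2(b). The last statement follows from Theorem 1 and $b\le k$. ∎

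## 4 Applications

The proofs of the following corollaries are in Appendix E. The first concerns arbitrary events, given by truth tables.

**Corollary 1.** *Fix $k$ and $\alpha>0$. Suppose each bad event depends on at most $k$ independent finite variables. Suppose also that the probabilities of the events, multiplied by $1+\alpha$, satisfy Shearer's condition for the graph joining events that share a variable. Then an assignment avoiding all the events can be found in deterministic polynomial time.*

**Corollary 2.** *Consider a CNF formula in which each clause has exactly $k$ distinct variables and each variable occurs at most $\Delta$ times. Let $0<\alpha<1$. A satisfying assignment can be found deterministically:*

(a) *in time $L^{O(1)}$, if $\Delta\le2^k/(16(k+1)^2)$;*

(b) *in time $2^{O((k^2/\alpha)\log(2k/\alpha))}L^{O(1)}$, if each clause meets at most $d$ others and $(1+\alpha)e(d+1)\le2^k$;*

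(c) *in time $f(k,\alpha)L^{O(1)}$ for some function $f$, if $e(1+k\Delta/2)\le(1-\alpha)2^k$.*

The range in (c) is asymptotically optimal, because unsatisfiable formulas exist with $\Delta=(2/e+o(1))2^k/k$ (Gebauer, Szabó and Tardos, 2016). In all three ranges, the earlier derandomizations have an exponent of $L$ that grows with $k$. For fixed $\alpha$, part (b) is polynomial when $k=O(\sqrt{\log L/\log\log L})$.

**Corollary 3.** *Fix $\varepsilon>0$. There is a deterministic polynomial-time algorithm with the following guarantee. Given any $k\ge2$, a $k$-uniform hypergraph of maximum degree $\Delta\ge1$, and an integer $q\ge(1+\varepsilon)(ek\Delta)^{1/(k-1)}$, it finds a $q$-coloring with no monochromatic edge.*

# Supplementary Materials

## A Proof of Lemma 2

**Part (a).** The width bound is immediate. Let $N_A(H)$ be the number of occurrences of $A$ in $H$. Lemma 1(a) gives $t_A\partial_AW_B=t_B\partial_BW_A$. Summing over $B$ and taking the part of degree $j$ yields
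$$\sum_{H\text{ pyramid},\ |H|=j}N_A(H)\,p^H=j\,W_{A,j}(p).$$
If $T(H)$ involves the entry $(v,i)$, then $H$ has a letter $A\ni v$. So the load of that entry is at most
$$\sum_{j>\kappa}j\sum_{A\ni v}W_{A,j}(p)\le c\sum_{j>\kappa}j\rho^j\le\frac{c(\kappa+1)\rho^{\kappa+1}}{(1-\rho)^2}.$$

**Part (b).** Suppose the algorithm picks $m\kappa+1$ patterns, forming a word $w=A_1A_2\cdots$. When it picks the $i$-th pattern involving $v$, the current value of $v$ is the entry $(v,i)$. Thus the table contains $T(w)$.

Let $P_s$ be the set of positions below or equal to $s$ in the order of $w$. It is a pyramid. It is also closed downward, so some word equivalent to $w$ lists $P_s$ first. Hence $T(P_s)\subseteq T(w)$.

Some letter occurs at least $\kappa+1$ times, and its occurrences form a chain. So there is a first position $s$ with $|P_s|>\kappa$. The set $P_s\setminus\{s\}$ is the union of the sets $P_i$ over its maximal positions $i$. These positions are covered by $s$, so $A_i\simeq A_s$. They are pairwise incomparable, so their letters are distinct and nonadjacent. There are therefore at most $b$ of them, and each has $|P_i|\le\kappa$.

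It follows that $\kappa<|P_s|\le b\kappa+1$. The table then contains the pattern $T(P_s)\in\mathcal T_\kappa$, a contradiction.

**Part (c).** In a pyramid, define the depth of a position as the length of a longest chain from it to the apex. Each position of depth $j\ge1$ is covered by one of depth $j-1$. Choose one such position as its parent.

This gives a rooted tree labeled by patterns, in which each label lies in the closed neighborhood of its parent's label. Positions of equal depth are incomparable, so siblings have distinct labels. Listing the labels by decreasing depth recovers the pyramid.

Conversely, take any rooted tree in which each label lies in the closed neighborhood of its parent's label. Listing it by decreasing depth gives a pyramid, because every node lies below its parent. There are at most $m(4(d+1))^j$ such labeled plane trees with $j$ nodes. We enumerate them for $\kappa<j\le b\kappa+1$, compute their table patterns, and remove duplicates. ∎

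## B Proof of Theorem 1

Put $\delta=\alpha/3$ and $t=(1+\delta)p$, and note that $(1+\delta)^2\le1+\alpha$. Fix $v$. Let $t'$ be obtained from $t$ by multiplying the coordinates $A\ni v$ by $1+\delta$. Shearer's condition gives $Z(t)>0$ and $Z(t')>0$.

The patterns involving $v$ form a clique, so each monomial of $Z$ contains at most one of them. By Lemma 1,
$$Z(t')=Z(t)+\delta\sum_{A\ni v}t_A\partial_AZ(t)=Z(t)\Big(1-\delta\sum_{A\ni v}W_A(t)\Big).$$
Therefore
$$\sum_{j\ge1}(1+\delta)^j\sum_{A\ni v}W_{A,j}(p)<\frac1\delta .$$
All terms are nonnegative, so each is at most $1/\delta$. ∎

## C Analysis of the Capacity

Throughout this appendix, fix $x\in(\tau,1-\tau)^q$ with $q\le M$. Write $y,E,r$ for their values at $x$, and assume
$$g(x)\ge1/M,\qquad 1-r+rx_i>0\quad\text{for all }i.\tag{2}$$
Since $g(x)\le ry$, we have
$$\frac1{2M}\le y\le M,\qquad M^{-2}\le r\le2,\qquad \frac\tau2\le E\le M.\tag{3}$$
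Also $q\ge2$, because $y>0$.

The function $g$ is not twice differentiable everywhere, so we use a smooth minorant:
$$\hat g(x')=\begin{cases}y(x')^2/(4E(x'))&\text{if }r<3/2,\\[2pt] r\,y(x')-r^2E(x')&\text{if }r\ge3/2.\end{cases}$$
In both cases $\hat g(x)=g(x)$. In the second case, $\hat g\le g$ everywhere. In the first case, $\hat g=g$ wherever $0\le y(x')/(2E(x'))\le2$. By (3), this includes a ball of radius $M^{-O(1)}$ around $x$.

Let $H=\nabla^2\hat g(x)$, and let $D$ be the diagonal matrix with entries $\partial_i\hat g(x)/x_i$.

**Lemma 3.** *We have $D\succeq r^2I$ and $H\succeq0$. Moreover,*
$$\operatorname{tr}\big((D+H)^{-1}D\big)\le q-1-\gamma,$$
*where $\gamma=M^{-C}$ for an absolute constant $C$.*

*Proof.* In both cases, $\partial_i\hat g(x)=r(1-r+2rx_i)$. By (2) this exceeds $r^2x_i$, so $D\succeq r^2I$. Put
$$s_i=1-r+4rx_i,\qquad \beta_i=x_i/s_i.$$
Then $3rx_i<s_i\le7$, and
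$$D+2r^2I=\operatorname{diag}(r/\beta_i).$$
Let $\Theta=\operatorname{tr}((D+H)^{-1}H)$. The trace in the lemma equals $q-\Theta$, so we must show $\Theta\ge1+\gamma$.

*Case $r\ge3/2$.* Here $H=2r^2I$, and
$$\Theta=\sum_i\frac{2rx_i}{s_i}=\sum_i\Big(\frac12+\frac{r-1}{2s_i}\Big)\ge1+\frac1{14}.$$

*Case $r<3/2$.* Here $y=2rE$. Differentiating twice gives
$$H=2r^2I+\frac{\xi\xi^\top}{2E},\qquad \xi_i=1-2r+4rx_i=s_i-r.$$
Let $\sigma=\sum_i\xi_i^2\beta_i/(2rE)$. The Sherman–Morrison formula gives
$$\Theta=2r\sum_i\beta_i-\frac{\sum_i\xi_i^2\beta_i^2}{E(1+\sigma)}+\frac\sigma{1+\sigma}.$$
Using $y=2rE$ and $E=\sum_j\beta_js_j(1-x_j)$, we rearrange this as
$$E(1+\sigma)(\Theta-1)=\sum_j\beta_j\Big[\,y+\sum_{i\ne j}\xi_i^2\beta_i-s_j(1-x_j)\Big].\tag{4}$$

We bound each bracket from below. Put $\omega_i=x_i(1-2r+2rx_i)$. The identity $y=2rE$ says that $\sum_i\omega_i=1$. Since $\xi_i^2/s_i\ge s_i-2r$,
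$$\xi_i^2\beta_i+x_i\ge x_i(s_i-2r+1)=2\omega_i+rx_i.\tag{5}$$
In addition,
$$2\sum_{i\ne j}\omega_i=2(1-\omega_j)=2(1-x_j)(1+2rx_j)=(1-x_j)(1+s_j+r).\tag{6}$$
Substitute $y=\sum_{i\ne j}x_i-(1-x_j)$ into the $j$-th bracket. By (5) and (6), that bracket equals
$$\sum_{i\ne j}(\xi_i^2\beta_i+x_i)-(1+s_j)(1-x_j)\ \ge\ r\sum_{i\ne j}x_i+r(1-x_j)\ \ge\ ry.$$
Since $\sum_j\beta_j\ge1/7$, equation (4) now gives
$$\Theta-1\ge\frac{2r^2}{7(1+\sigma)}.$$
Finally, $|\xi_i|\le7$ and $\beta_i\le1/(3r)$. So (3) gives $\sigma\le M^{O(1)}$, and hence $\Theta-1\ge M^{-O(1)}$. ∎

## D Analysis of the Descent and Proof of Theorem 2

We may assume $k\le n$, since otherwise we can replace $k$ by $n$. Then $M=L^{O(1)}$. Call a state *valid* if $z$ lies in the unit cube, no current pattern is empty, every $h_v$ is positive, and $\Phi\le M$. In a valid state, $1/M\le h_v\le2M$.

The proof has three steps. We check the initial state, bound the cost of the discrete moves, and then count the descent steps.

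**Step 1: Initialization.** At the initial weights,
$$F_v\le\frac{(1+2/k)^k}{16(k+1)^2}\le\frac{e^2}{16(k+1)^2}<1.$$
Assigning a value of weight at least one increases no monomial $z^A$, so this bound survives line 1. Every monomial stays below one, whereas an empty pattern has monomial one. So no pattern becomes empty.

Each remaining variable has $y=2/k$ and $E\le1+y$. Taking $r=y/(2(1+y))$ in (1) gives
$$g(z_v)\ge\frac{y^2}{4(1+y)}=\frac1{k(k+2)}\ge\frac1{(k+1)^2}.$$
Since $1-e^2/8>1/14$, we get $h_v\ge1/(14(k+1)^2)$. Thus the loop starts in a valid state with $\Phi\le M-1$.

**Step 2: Discrete moves.** Deleting $(v,a)$ increases no $F_u$. Keeping $r=r_v$ in (1) shows that $g(z_v)$ falls by at most
$$r_vz_{v,a}(1-r_v+r_vz_{v,a})\le2z_{v,a}.$$
We consider the three reasons for pruning.

- If $z_{v,a}\le\tau$, then $h_v$ falls by at most $2\tau$.
- If $1-r_v+r_vz_{v,a}\le0$, then $g(z_v)$ does not fall.
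- If $\{(v,a)\}$ is a pattern, then $F_v$ falls by at least $z_{v,a}$, so $h_v$ does not fall.

A Fix move happens only when no pattern is a singleton, so it creates no empty pattern. It raises each monomial by at most $\tau$. Hence each remaining slack falls by at most $2M\tau$.

In all cases, a discrete move from a valid state leaves every slack at least $1/(2M)$. It raises each $1/h_u$ by at most $4M^3\tau$, and so raises $\Phi$ by at most $4M^4\tau=1/M$. Every discrete move removes a pair, so there are fewer than $M$ of them. Together they raise $\Phi$ by less than one.

**Step 3: Descent steps.** We use the following lemma, proved in Section D.1.

**Lemma 4.** *Consider a valid state with an unassigned variable, in which neither Prune nor Fix applies. In deterministic polynomial time, one can compute new weights of $O(\log M)$ bits each that give a valid state and decrease $\Phi$ by at least $M^{-O(1)}$.*

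By Steps 1 and 2 and Lemma 4, the state is always valid. Since $\Phi\ge0$, there are only $M^{O(1)}$ descent steps. The algorithm therefore assigns all variables in polynomial time.

No pattern ever becomes empty, so every pattern is eventually discarded. A pattern is discarded only when it contains a pair that the final assignment does not use. Hence the final assignment avoids $\mathcal A$. ∎

### D.1 Proof of Lemma 4

Since neither Prune nor Fix applies, every $z_v$ satisfies the assumptions of Appendix C. Let $\hat g_v,D_v,H_v$ be the corresponding objects, and let $q_v$ be the current domain size. Define
$$\hat h_v=\hat g_v-2F_v,\qquad \hat\Phi=\sum_v1/\hat h_v.$$

On the unit cube, every partial derivative of $F_v$, of any order, lies in $[0,m]$. Together with (3), this gives a ball of radius $M^{-O(1)}$ around $z$, inside the cube, on which:

- $h_v\ge\hat h_v\ge1/(2M)$, so that $\Phi\le\hat\Phi$, with equality at $z$;
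- the first three derivatives of $\hat\Phi$ have norm at most $M^{O(1)}$.

We show that at $z$, the function $\hat\Phi$ has either a large partial derivative or a direction of negative curvature.

**Derivatives.** Put $w_v=h_v(z)^{-2}\ge1/(4M^2)$. For a pattern $A$, let $u_A$ be the vector with entry $1/z_\ell$ at each pair $\ell\in A$ and zero elsewhere. Define
$$S=2\sum_A\Big(\sum_{v\in A}w_v\Big)z^A\,u_Au_A^\top\ \succeq\ 0.$$
A pattern uses at most one value of each variable, so each diagonal block $S_{vv}$ is a diagonal matrix. Let $\mathbf D$ and $\mathbf H$ be block diagonal, with blocks $w_vD_v$ and $w_vH_v$. Since each $z^A$ is multilinear,
$$\partial_\ell\hat\Phi=z_\ell\,(S_{\ell\ell}-\mathbf D_{\ell\ell}),\tag{7}$$
$$\nabla^2\hat\Phi=S-\operatorname{Diag}(S)-\mathbf H+2\sum_vh_v^{-3}\,\nabla\hat h_v\nabla\hat h_v^\top.\tag{8}$$
By Lemma 3 and (3), $\mathbf D\succeq\lambda I$ with $\lambda=1/(4M^6)$. Put $\eta=\gamma/(4M)$.

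**Case 1: some $\ell$ has $|S_{\ell\ell}-\mathbf D_{\ell\ell}|>\eta\mathbf D_{\ell\ell}$.** Then (7) gives $|\partial_\ell\hat\Phi|\ge\tau\eta\lambda$.

**Case 2: $(1-\eta)\mathbf D\preceq\operatorname{Diag}(S)\preceq(1+\eta)\mathbf D$.** Let $B=\mathbf D+\mathbf H$ and $R=\sum_v(q_v-1)$, so that $1\le R\le M$. The matrix $B$ is block diagonal and each $S_{vv}$ is diagonal. Lemma 3 therefore gives
$$\operatorname{tr}(B^{-1}S)\le(1+\eta)\sum_v\operatorname{tr}\big((D_v+H_v)^{-1}D_v\big)\le(1+\eta)(R-\gamma)\le(1-3\eta)R.$$

Let $U$ be the subspace orthogonal to all the gradients $\nabla\hat h_v$. There is one gradient per variable, so $\dim U\ge R$. Choose $R$ vectors in $U$ that are orthonormal for the inner product defined by $B$, and extend them to an orthonormal basis of the whole space.

The sum of $\delta^\top S\delta$ over this basis equals $\operatorname{tr}(B^{-1}S)$, and every term is nonnegative. So some $\delta\in U$ satisfies
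$$\delta^\top B\delta=1,\qquad \delta^\top S\delta\le1-3\eta.$$
The last term of (8) vanishes on $U$, and $\operatorname{Diag}(S)+\mathbf H\succeq(1-\eta)B$. Thus $\delta^\top\nabla^2\hat\Phi\,\delta\le-2\eta$. Since $\|\delta\|^2\le1/\lambda$, the Hessian has an eigenvalue at most $-2\eta\lambda$.

**Taking the step.** The gradient and the Hessian are rational and can be computed exactly.

In Case 1, move along the coordinate $\ell$ in the direction that decreases $\hat\Phi$.

In Case 2, the matrix $\nabla^2\hat\Phi+\eta\lambda I$ is not positive semidefinite. Symmetric Gaussian elimination finds, in polynomial time, a rational vector on which its quadratic form is negative. Scale this vector to have norm between $1/2$ and $1$, and choose its sign so that its inner product with the gradient is nonpositive.

In either case, Taylor's theorem and the derivative bounds show that a step of suitable length $M^{-O(1)}$ stays well inside the ball and decreases $\hat\Phi$ by $M^{-O(1)}$. Rounding the new point to a sufficiently fine grid of mesh $M^{-O(1)}$ preserves half of this decrease. Since $\Phi\le\hat\Phi$ on the ball, with equality at $z$, the new state is valid and $\Phi$ has decreased by at least as much. ∎

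## E Proofs of the Applications

**Proof of Corollary 1.** We may assume $\alpha\le1$. Replace each event by the patterns that list its violating assignments, each on the full variable set of that event. In the dependency graph, this replaces each vertex by a clique.

The new polynomial $Z$ is the old one, with the variable of each event replaced by the sum of the variables of its patterns. So Shearer's condition still holds with slack $1+\alpha$. The new degree is at most the number of patterns, which is polynomial in the input length. Now apply Theorem 3. ∎

**Proof of Corollary 2.** Each clause forbids one pattern. With uniform variables, every load is at most $\Delta2^{-k}$, so (a) follows from Theorem 2. Part (b) follows from Theorem 3, since $d+1\le2^k$.

For (c), we bias the variables following Gebauer, Szabó and Tardos (2016). Let $G$ join exactly the conflicting pairs. Let $n_{v,a}$ be the number of patterns containing $(v,a)$, and set
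$$\mu=\frac2{k\Delta},\qquad \pi_{v,a}\propto(1+\mu)^{-n_{v,1-a}}.$$
By the inequality of arithmetic and geometric means,
$$\pi_{v,a}(1+\mu)^{n_{v,1-a}}=\frac1{(1+\mu)^{-n_{v,0}}+(1+\mu)^{-n_{v,1}}}\le\frac{(1+\mu)^{\Delta/2}}2.$$
Since $\deg(A)\le\sum_{(v,a)\in A}n_{v,1-a}$, we get
$$p_A(1+\mu)^{\deg(A)+1}\le e2^{-k}(1+\mu)=\mu\,e2^{-k}(1+k\Delta/2)\le(1-\alpha)\mu.$$

Put $t=p/(1-\alpha)$. Appendix A encodes pyramids injectively by rooted trees in which the children of each node carry distinct labels from its closed neighborhood. The inequality $t_A(1+\mu)^{\deg(A)+1}\le\mu$ and induction on the height show that the trees with root $A$ have total $t$-weight at most $\mu$. Hence
$$\sum_{A\ni v}W_A(t)\le\Delta\mu\le2.$$
So the $(2,1-\alpha)$ exponential decay property holds. Both $d\le k\Delta$ and $b\le d+1$ are bounded in terms of $k$, and Theorem 3 completes the proof. ∎

**Proof of Corollary 3.** We may assume that $q$ is less than the number of vertices, since otherwise every vertex can receive its own color. Color uniformly, and forbid the $q$ monochromatic patterns on each edge. Every load is at most
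$$\Delta q^{1-k}\le\frac{(1+\varepsilon)^{1-k}}{ek}.$$
There is a $k_0(\varepsilon)$ such that this is at most $1/(16(k+1)^2)$ for all $k\ge k_0(\varepsilon)$. For these $k$, apply Theorem 2.

For $k<k_0(\varepsilon)$, the event that an edge is monochromatic has probability $p=q^{1-k}$ and shares variables with at most $d=k(\Delta-1)$ other such events. Then $(1+\varepsilon)ep(d+1)\le1$, and Corollary 1 applies. ∎
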